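# Coherent eigenvarieties for arbitrary Shimura varieties at arbitrary primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct equidimensional eigenvarieties of overconvergent coherent cusp forms, with the expected fibre over every weight and with Zariski dense classical points. The Shimura datum need not be of PEL or abelian type, and the group need not be unramified or quasi-split at $p$.

## 1. Introduction

### 1.1 Previous results

Such eigenvarieties were constructed in the following cases.

* Siegel varieties: Andreatta–Iovita–Pilloni [AIP].
* PEL data with non-empty ordinary locus: Brasca [Br].
* PEL data of types A and C, unramified at $p$: Hernandez [He, Theorem 1.1]. This is the theorem we improve.
* Data of **abelian type** with $G_{\math3Q_p}$ **quasi-split**: Boxer–Pilloni [BP], who also treat higher coherent cohomology.

The last is the most general result I know; I could not search the literature. The eigenvarieties of Emerton, Urban, Hansen and Hill–Loeffler exist for more general groups. They interpolate Betti or completed cohomology, and do not show that every overconvergent coherent eigenform moves in a family.

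We remove both hypotheses of [BP] for cusp forms in degree zero, which is the setting of [He].

### 1.2 The theorem

Let $(G,\mathcal X)$ be a Shimura datum. We make the usual normalisation that $Z_G(\mathbb Q)$ is discrete in $Z_G(\mathbb A_f)$. It holds for Hodge type data, for adjoint data, and for any datum after dividing by a central torus.

Let $p$ be any prime and $C=\mathbb C_p$. Fix an embedding of the reflex field in $C$, a neat tame level $K^p$, and the following data.

* Any parabolic $Q=LN$ of $G_{\mathbb Q_p}$. Put $H=L/L^{\rm der}$.
* A maximal torus $T\subset L_C$ and a Borel subgroup $B=TB^u\subset Q_C$.
* A split reductive $\mathcal O_C$-model $\mathbf G$ of $G_C$ in which $T$ extends to a maximal torus.
* An open subgroup $L_0\subset L(\mathbb Q_p)\cap\mathbf G(\mathcal O_C)$, with image $H_0\subset H(\mathbb Q_p)$.

Let $P=MR\supset B$ be the Hodge–Tate parabolic, with Levi $M\supset T$ and unipotent radical $R$. Let $\delta$ and $\lambda$ be the sums of the roots in $R$ and in $N$ respectively. The weight space $\mathcal W=\operatorname{Hom}_{\rm cont}(H_0,\mathbb G_m)$ has dimension $\dim H$. A weight is *locally algebraic* if it is $\chi\epsilon$ with $\chi\in X^*(H_C)$ and $\epsilon$ of finite order.

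For $\sigma\in X^*(T)$ and $\kappa\in\mathcal W(C)$, §3 defines the space $S^\dagger_\sigma(\kappa)$ of overconvergent locally analytic cusp forms. It carries an action of a commutative Hecke algebra $\mathbb T$. Slopes refer to a controlling operator $U\in\mathbb T$.

**Main Theorem.** *There is an integer $c\ge0$, depending only on $(G_C,P)$, with the following property. Suppose that*
$$\sigma-c\delta\ \text{ is dominant for }L.\tag{$*$}$$
*Then there are a rigid space $\mathcal E$ over $C$, a locally finite map $w:\mathcal E\to\mathcal W$ and a homomorphism $\mathbb T\to\mathcal O(\mathcal E)$ such that:*

1. *$\mathcal E$ is equidimensional of dimension $\dim\mathcal W$. The finite slope forms give a coherent sheaf on $\mathcal E$ that is flat over $\mathcal W$.*
2. *For every $\kappa\in\mathcal W(C)$, the fibre $w^{-1}(\kappa)$ is in bijection with the finite slope $\mathbb T$-eigensystems in $S^\dagger_\sigma(\kappa)$.*
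3. *Classical cusp forms of weight $\sigma+\chi$ and nebentypus $\epsilon$ embed in $S^\dagger_\sigma(\chi\epsilon)$. If $k\ge1$ and $\sigma+\chi-k\lambda$ is dominant, all forms of slope $<k$ are classical.*
4. *Classical points are Zariski dense in $\mathcal E$, and accumulate at every point of locally algebraic weight.*

### 1.3 What is new

**Quasi-split groups.** Take $Q$ to be a Borel subgroup and $\sigma=0$. Then $(*)$ is empty and $\dim\mathcal E=\operatorname{rank}G$. This gives the conclusions of Hernandez's theorem, now also for data of non-abelian type ($E_6$, $E_7$, mixed type $D$). In particular, every finite slope holomorphic cusp eigenform on these varieties lies in a family of full dimension, whether or not its weight is cohomological.

**Groups that are not quasi-split.** Take $Q$ minimal. Here the theorem is new even for PEL data. For example, a unitary similitude group with $G_{\mathbb Q_p}=\mathbb G_m\times \mathrm{GL}_m(\mathbb D)$, where $\mathbb D$ is a division algebra, has $(m+1)$-dimensional families in every signature. Condition $(*)$ concerns only the part of the weight that is held fixed. It holds on a translate of the $L$-dominant cone, and $c$ is independent of $p$, the level, $\kappa$ and the slope.

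We work over $\mathbb C_p$ and do not discuss descent. As in [CHJ, BP], overconvergent forms are defined by the Hodge–Tate period map rather than by canonical subgroups. The slope bound in (3) is not claimed to be optimal.

### 1.4 Method and credit

The main point is the vanishing theorem, Theorem 5.1. Earlier proofs use affinoid subsets of the minimal compactification and integral models of the boundary. We use neither integral models of the boundary nor perfectoidness, and our domains need not be affinoid.

Witaszek's semiampleness theorem provides a substitute for the formal models of [S3]. We deduce a Kodaira vanishing theorem for $\mathcal O^+/p$ and transfer it to coherent cohomology by a Hodge–Tate spectral sequence. Almost Kodaira vanishing is an idea of Bhatt [Bh], which Lan–Pan [LP] applied to completed cohomology. Working on flag bundles follows [AIP]. Our classicality proof is a variant of Kassaei's gluing method [Ka].

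## 2. Results used

Rigid spaces are viewed as adic spaces, and norms are evaluated at rank one points. Put $\Lambda=\mathcal O_C/p$. "Almost zero" means killed by $p^\varepsilon$ for all rational $\varepsilon>0$.

Bold letters denote the integral models determined by $\mathbf G$. We write $\mathbf Z[0]$ for the generic fibre of the $p$-adic completion of $\mathbf Z$. For a group, $\mathbf Z[m]$ is the congruence subgroup of level $p^m$.

Let $\mathcal R=\mathcal O^+/p$ on the étale site. Its stalk at a geometric point $\operatorname{Spa}(k,k^+)$ is $k^+/p$. We use from [Hu, §§2.6, 2.8] the formula for stalks of direct images, and the bound $2\dim$ for the torsion cohomological dimension of quasi-compact separated spaces over $C$. We also use GAGA, Raynaud's theory of formal models and Kempf vanishing.

**(A) Compactifications** [Mu, Ha, Pi]. A *model of level* $K\subset G(\mathbb Q_p)$ is a smooth projective toroidal compactification $j:\mathrm{Sh}_{K^pK}\hookrightarrow X$ with strict normal crossings boundary $D$. It has dimension $d=\dim G/P$ and is defined over a finite extension of $\mathbb Q_p$.

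It carries the automorphic $M$-torsor $\mathcal M$, and $\Omega^1_X(\log D)$ is the bundle attached to $\mathfrak g/\mathfrak p$. The bundle $\omega=\Omega^d_X(\log D)$ is the pullback of an ample bundle on the minimal compactification $X^*$.

If $gK'g^{-1}\subset K$, the action of $g$ extends to a map $[g]:X'\to X$ from any sufficiently fine model of level $K'$, compatibly with the torsors. The same holds for $G(\mathbb A_f^p)$. We write these actions on the left.

**(B) The period map** ([DLLZ]; see [BP, §4.4] and [RC, §4.2]). This holds for every Shimura datum. Let $X_\infty$ be the limit, as a diamond, of the normalisations of $X$ in the $\mathrm{Sh}_{K^pK'}$. After trivialising $\mathbb Z_p(1)$, there is a $K\times M$-equivariant map
$$\Pi:\mathcal M\times_XX_\infty\to (G/R)^{\rm an}.$$
It satisfies $\Pi\circ[g]=g\Pi$ and is invariant under $G(\mathbb A_f^p)$.

**(C) Hodge–Tate comparison** [S1, Lemmas 4.5, 5.5], [S2, Proposition 3.23]. On a smooth rigid space over $C$, the $i$-th direct image of $\widehat{\mathcal O}$ from the pro-étale to the étale site is functorially $\Omega^i$. If an affinoid $W$ maps to the $d$-dimensional torus by a composite of rational embeddings and finite étale maps, then
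$$\textstyle\bigwedge^i\mathcal O^+(W)^d\to H^i(W,\widehat{\mathcal O}^+)$$
has kernel and cokernel killed by a power of $p$.

**(D) Nearby cycles** [Za]. Let $\mathfrak Z$ be an admissible formal $\mathcal O_C$-scheme with generic fibre of dimension $d$, and let $\mathbb L$ be a Zariski-constructible $\mathbb F_p$-sheaf on the generic fibre. The direct images of $\mathbb L\otimes\mathcal R$ on $\mathfrak Z_\Lambda$ are quasi-coherent and almost coherent. They are almost zero in degrees $>d$.

**(E) Semiampleness** [Wi]. A line bundle on a projective scheme over the ring of integers of a finite extension of $\mathbb Q_p$ is semiample if it is semiample on both fibres.

**(F) The eigenvariety machine** [Bu, §5], [Ch, §6.4]. Let $\operatorname{Sp}A$ be a finite disjoint union of closed polydiscs. Let $S$ be a *projective* Banach $A$-module, meaning a summand of an orthonormalisable one. Suppose $\mathbb T$ acts continuously on $S$ with $U$ compact. Then there is an eigenvariety with the following properties.

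* It is equidimensional of dimension $\dim A$, and each irreducible component has Zariski open image in $\operatorname{Sp}A$.
* Locally it is the spectrum of the Hecke algebra of a finite projective Riesz summand of $S$.
* Its points over $\kappa$ are the finite slope eigensystems of $S\widehat\otimes_A\kappa$.
* It commutes with restriction to open subsets of the base. It is unchanged by a *link*, meaning a pair of equivariant maps $S\rightleftarrows S'$, one of them compact, with both composites equal to $U$.

## 3. Overconvergent cusp forms

### 3.1 The flag bundle

Put $F=\mathcal M/(B\cap M)$ and $\mathcal T=\mathcal M/(B^u\cap M)$. Then $F$ is smooth and projective, and $\mathcal T\to F$ is a $T$-torsor. At infinite level, $\Pi$ maps them to $G/B$ and $G/B^u$.

For $\nu\in X^*(T)$, let $\mathcal L_\nu$ be the line bundle on $F$ of functions on $\mathcal T$ with $f(y\tau)=\nu(\tau)f(y)$. By Borel–Weil, $H^0(F,\mathcal L_\nu(-D))$ is the usual space of vector-valued cusp forms of weight $\nu$. We write $\mathcal O(\nu)$ for the analogous bundle on $G/B$.

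We have $|X_\infty|/K=|X|$, and likewise for $F,\mathcal T,\mathcal M$. So a $K$-stable open $\Theta\subset G/B$ defines an open $F(\Theta)\subset F$, which is quasi-compact if $\Theta$ is. In the same way, a $K$-stable reduction of $G/B^u$ or $G/R$ to an open subgroup of $T$ or $M$ defines an open subspace of $\mathcal T$ or $\mathcal M$. This subspace is smooth and surjective over its base, and is an étale torsor under that subgroup.

### 3.2 Levels and weights

Choose a cocharacter $\eta$ over $\mathbb Q_p$ with centraliser $L$ that is positive on the roots of $N$. Put $t=\eta(p)$. Let $\bar N$ be opposite to $N$, and set
$$\bar{\mathcal N}_r=t^{-r}\bar{\mathbf N}[0]t^r,\qquad \Theta_r=\bar{\mathcal N}_rQ/B=t^{-r}\Theta_0 .$$
For $r\ge1$ we have the Iwahori factorisation
$$\mathbf G[0]\cap t^{-r}\mathbf G[0]t^r=\bar{\mathcal N}_r\,\mathbf L[0]\,\mathbf N[0].$$
This group reduces into $\mathbf Q$ modulo $p^r$, so its middle component modulo $p^r$ is a homomorphism. Let $\bar N_r$ and $N_0$ be the groups of $\mathbb Q_p$-points in $\bar{\mathcal N}_r$ and $\mathbf N[0]$. For large $r$ it follows that $K_r=\bar N_rL_0N_0$ is a compact open subgroup stabilising $\Theta_r$.

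Let $a:\bar NLN\to H$ be the projection. By the same factorisation, $K_r$ stabilises
$$\widetilde\Theta_r=\{g\in\bar{\mathcal N}_rQ: a(g)\in H_0\mathbf H[r]\}/B^u.$$
This is a torsor over $\Theta_r$ under $T_r=T\cap a^{-1}(H_0\mathbf H[r])$.

Let $\Delta=\operatorname{Sp}A\subset\mathcal W$ be a point or a finite disjoint union of closed polydiscs, with character $\kappa:H_0\to A^\times$. For large $r$, the formula $\exp\circ\, d\kappa\circ\log$ extends $\kappa$ analytically to $H_0\mathbf H[r]$. The functions on $\mathcal T(\widetilde\Theta_r)\times\Delta$ satisfying
$$f(y\tau)=\sigma(\tau)\,\kappa(a(\tau))\,f(y)\qquad(\tau\in T_r)$$
form, by étale descent, a line bundle $\mathcal L$ on $F(\Theta_r)\times\Delta$. These bundles are compatible as $r$ grows. At level $K_r$, define
$$S_r(\Delta)=H^0(F(\Theta_r)\times\Delta,\mathcal L(-D)),\qquad S_\sigma^\dagger(\kappa)=\varinjlim_rS_r(\{\kappa\}).$$

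For a map of models $q:X'\to X$ with $K'$ normal in $K$, normality of $X$ gives $(q_*\mathcal O(-D'))^{K/K'}=\mathcal O(-D)$. Hence these spaces do not depend on the model, and invariant sections descend from deeper levels.

### 3.3 Hecke operators

Let $Z^+$ be the monoid of $z\in Z_L(\mathbb Q_p)$ with $|\alpha(z)|\le1$ for all roots $\alpha$ of $N$. Put
$$(U_zf)(y)=\sum_{n\in N_0/zN_0z^{-1}}f(z^{-1}n^{-1}y\,z).$$
The last $z$ acts through $T$. The formula makes sense because $z^{-1}\widetilde\Theta_rz\subset\widetilde\Theta_r$.

The sum is the trace from $K_r\cap zK_rz^{-1}=\bar N_rL_0\,zN_0z^{-1}$ to $K_r$. Thus $U_z$ acts continuously on $S_r(\Delta)$, and $U_zU_{z'}=U_{zz'}$. Let $\mathbb T$ be generated by the $U_z$ and the spherical Hecke operators away from $p$ and the level. Put $U=U_t$.

Since $t^{-1}\Theta_r=\Theta_{r+1}$ and $t^{-1}\bar N_rt=\bar N_{r+1}$, the formula for $U$ defines a map
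$$U':S_{r+1}(\Delta)\to S_r(\Delta).\tag{1}$$
Both of its composites with restriction equal $U$.

### 3.4 Classical forms

Let $\kappa=\chi\epsilon$. The function $\epsilon\circ a\circ\Pi$ is locally constant, and is invariant under $y\mapsto z^{-1}n^{-1}yz$. Division by it identifies $S_r(\{\kappa\})$ with the cuspidal sections of $\mathcal L_{\sigma+\chi}$ over $\Theta_r$, at level $\ker(\epsilon|K_r)$, on which $K_r$ acts by $\epsilon$. Under this identification $U_z$ is $(\sigma+\chi)(z)$ times the usual double coset operator. A form is *classical* if it extends to a cuspidal section on all of $F$.

**Lemma 3.1.** *$F(\Theta_r)$ meets every connected component of $F$. Hence restriction of classical forms is injective.*

*Proof.* The image $G'$ of $G^{\rm sc}(\mathbb Q_p)$ acts trivially on the set of components of the tower [De, §2.1]. It is Zariski dense in $G^{\rm der}$, so it moves any point of $G/B$ into $\bar NQ/B=\bigcup_s t^s\Theta_r$. It also contains an element acting on $G/B$ as a positive power of $t$. So it moves any point into $\Theta_r$. ∎

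## 4. Kodaira vanishing modulo $p$

Put $\mathbf{Fl}=\mathbf G/\mathbf P$. Its anticanonical bundle $\mathcal O(1)$ has weight $\delta$, and is ample and globally generated.

At a level contained in $\mathbf G(\mathcal O_C)$, the open $(\mathbf G/\mathbf R)[0]$ defines an $\mathbf M[0]$-torsor $\mathcal M^+\subset\mathcal M$. This gives étale $\mathcal O^+$-lattices in the automorphic bundles.

Sections of $\mathcal R$ on quasi-compact spaces commute with the limit defining $X_\infty$. So the reduction of $\Pi$ modulo $p$ on $\mathcal M^+$ is defined at a finite level. After passing to a model of deeper level, we therefore have a morphism of locally ringed topoi
$$\phi:(X_{\text{ét}},\mathcal R)\to\mathbf{Fl}_\Lambda$$
and an identification of $\mathcal M^+\bmod p$ with $\phi^*(\mathbf G/\mathbf R)$. We call such a model *deep*, and fix one in this section. In particular $\omega^+/p=\phi^*\mathcal O(1)$.

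**Lemma 4.1.** *There are $b\ge1$, a flat projective $\mathcal O_C$-model $\mathfrak X^*$ of $X^*$, and an ample line bundle $\mathfrak A$ on $\mathfrak X^*$ whose pullback to $(X_{\text{ét}},\mathcal O^+)$ is $(\omega^+)^b$.*

*Proof.* Let $s_0,\dots,s_e$ be global sections generating $\omega^+/p$. We first lift powers of them locally in the analytic topology.

Let $x$ be a Berkovich point. Lift the germs of the $s_i$ over a finite extension of its residue field. The local ring at $x$ is henselian. So we obtain an affinoid neighbourhood $W$, a finite étale cover $W'\to W$ with a single point $x'$ over $x$, and sections $u_i\in\omega(W')$ with $|u_i-s_i|(x')\le|p|$.

The function $\max(|u_i-s_i|,|p|)$ is well defined and continuous. After shrinking $W$, we have $u_i\equiv s_i \bmod p^{1/2}$ on all of $W'$. The norm of $u_i$ is then a section on $W$ congruent to $s_i^{\deg(W'/W)}$.

By compactness there are $b$, a finite affinoid cover $(W_\alpha)$, and sections $u_{\alpha i}\in\omega^b(W_\alpha)$ with
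$$u_{\alpha i}\equiv s_i^b\pmod{p^{1/2}}.$$
Refine the cover so that on each $W_\alpha$ one of the $u_{\alpha i}$, call it $e_\alpha$, generates $(\omega^+)^b$. Since $\overline{\mathbb Q}_p$ is dense in $C$, we may take the cover and the sections to be defined over a finite extension $C_0/\mathbb Q_p$ containing $p^{1/2}$.

By Raynaud's theory there is a normal flat projective $\mathcal O_{C_0}$-model $\mathfrak X$ on which the $W_\alpha$ come from formal opens. By normality, power-bounded functions on these opens are regular. So the $e_\alpha$ define a formal line bundle, which algebraises to a model $\mathfrak L$ of $\omega^b$.

On the special fibre, the $u_{\alpha i}$ glue to sections generating $\mathfrak L$. On the generic fibre, $\mathfrak L$ is semiample by (A). By (E) it is semiample. Take $\mathfrak X^*$ to be the Proj of its section ring, base changed to $\mathcal O_C$, and replace $b$ by a multiple. ∎

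**Proposition 4.2.** *The complex $\mathcal G=R\phi_*(j_!\mathcal R)$ lies in $D^{[0,2d]}_{\rm qc}(\mathbf{Fl}_\Lambda)$. For all $k\ge1$ and $q>d$, the group $H^q(\mathcal G(k))$ is almost zero.*

*Proof.* **Quasi-coherence.** Let $g$ be a function on an affine open $O\subset \mathbf{Fl}_\Lambda$, and let $\iota:\phi^{-1}(O_g)\to\phi^{-1}(O)$ be the inclusion. In a geometric point $\operatorname{Spa}(k,k^+)$, the locus $|g|=1$ is empty if $g$ is nilpotent in $k^+/p$. Otherwise it is $\operatorname{Spa}(k,k^+[1/g])$. Taking stalks gives $R\iota_*\iota^*j_!\mathcal R=(j_!\mathcal R)[1/g]$. Hence $R\Gamma(O_g,\mathcal G)=R\Gamma(O,\mathcal G)[1/g]$, as required.

**Large twists.** We claim that for each $\varepsilon>0$,
$$p^\varepsilon H^q(\mathcal G(k))=0\qquad\text{for } q>d \text{ and } k\gg_\varepsilon0.\tag{2}$$
The derived pushforward of $j_!\mathcal R$ to $X^*$ is again the extension by zero of $\mathcal R$, by the stalk formula. Let $\Psi$ be its derived pushforward to $\mathfrak X^*_\Lambda$. Lemma 4.1 gives
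$$R\Gamma(\mathcal G(bk))=R\Gamma(\Psi\otimes\mathfrak A^k).$$

By (D), the cohomology sheaves of $\Psi$ are almost coherent, and almost zero above degree $d$. Serre vanishing holds for almost coherent sheaves up to any fixed $p^\varepsilon$. Indeed, push such a sheaf forward to projective space. It receives a map from a finite sum of twists of the structure sheaf, with almost coherent kernel and with cokernel killed by an arbitrarily small power of $p$. The usual descending induction then applies. This proves (2) for $b\mid k$.

For the other residue classes, resolve each $\mathcal O(i)$, $0<i<b$, on the left by finite sums of powers of $\mathcal O(b)$. These resolutions are locally split, and only their first $2d+1$ terms matter. This proves (2).

**Frobenius.** Fix $k\ge1$ and put $\mathcal N=\phi^*\mathcal O(k)$. Suppose the largest $q$ for which $E=H^q(X,j_!\mathcal N)$ is not almost zero satisfies $q>d$.

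Let $\gamma=p^{-s}$. Checking on stalks, the $p^s$-th power map is a Frobenius-semilinear isomorphism
$$\mathcal N/p^\gamma\xrightarrow{\ \sim\ }\mathcal N^{\otimes p^s}.$$
By (2) with $\varepsilon=1/3$, the group $H^q(X,j_!\mathcal N/p^\gamma)$ is killed by $p^{\gamma/3}$ for all large $s$.

Since $j_!\mathcal N$ is flat over $\Lambda$,
$$R\Gamma(X,j_!\mathcal N/p^\gamma)=R\Gamma(X,j_!\mathcal N)\otimes_\Lambda^{\mathbf L}\Lambda/p^\gamma .$$
By maximality of $q$, its $q$-th cohomology is almost isomorphic to $E/p^\gamma E$. Hence $p^{\gamma/2}E\subset p^\gamma E$. Iterating this and using $pE=0$ gives $p^{\gamma/2}E=0$. This holds for all large $s$, so $E$ is almost zero, a contradiction. ∎

The integer $b$ may depend on the level, but the range $k\ge1$ does not. This is why $c$ will be uniform.

Let $\mathbf V\subset\mathbf{Fl}$ be open. Call a locally free sheaf $\mathcal F$ on $\mathbf V_\Lambda$, possibly of infinite rank, *$e$-positive* if $H^q(\mathbf V_\Lambda,\mathcal F(k))=0$ for all $q>0$ and $k\ge-e$.

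**Lemma 4.3.** *There is $c_0$, depending only on $(G_C,P)$, such that:*

(a) *If $\mathcal F$ is $(e+c_0)$-positive, then each $\mathcal F\otimes\Omega^i_{\mathbf{Fl}}$ is $e$-positive.*

(b) *If $\mathcal F$ is $c_0$-positive, then $H^q(\phi^{-1}\mathbf V_\Lambda,\,j_!\phi^*\mathcal F)$ is almost zero for $q>d$.*

*Proof.* The pair $(\mathbf{Fl},\mathcal O(1))$ is defined over $\mathbb Z$. We choose the resolutions below over $\mathbb Z$. They stay exact over $\Lambda$ by flatness.

(a) Resolve $\Omega^i_{\mathbf{Fl}}$ on the left by sums of bundles $\mathcal O(-a)$ with $a\ge0$. Take $c_0$ larger than all $a$ occurring in the first $d+1$ terms. The claim follows because $\mathbf V_\Lambda$ has cohomological dimension at most $d$.

(b) By the projection formula, the group is $H^q(\mathbf V_\Lambda,\mathcal G\otimes\mathcal F)$.

Resolve the structure sheaf of the diagonal of $\mathbf{Fl}\times\mathbf{Fl}$ so that the $s$-th term is a sum of copies of $\mathcal O(-a_s)\boxtimes\mathcal O(-a_s)$, with $a_s\ge0$. Choose $a>a_s$ for all $s\le3d$, and take $c_0\ge2a$. Twist the resolution by $\mathcal O(a)\boxtimes\mathcal O(-a)$, which is trivial on the diagonal. Then tensor with $\mathcal G\boxtimes\mathcal F$ on $\mathbf{Fl}_\Lambda\times\mathbf V_\Lambda$.

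By the Künneth formula, the $s$-th term contributes copies of
$$R\Gamma(\mathcal G(a-a_s))\otimes^{\mathbf L}_\Lambda R\Gamma(\mathbf V_\Lambda,\mathcal F(-a-a_s))[s].$$
For $s\le3d$, this is almost concentrated in degrees $\le d$, by Proposition 4.2 and positivity. The rest of the resolution contributes in degrees at most $2d+2d-(3d+1)<d$. ∎

## 5. The vanishing theorem

Put $n=\dim G$ and $c=(n+1)c_0$.

**Theorem 5.1.** *Assume $(*)$. For every $\Delta$ and all large $r$,*
$$H^q(F(\Theta_r)\times\Delta,\mathcal L(-D))=0\qquad(q>0).$$

*Proof.* **Step 1: passage to deep level.** For a map of models $h:X'\to X$ we have $h^*\omega=\omega'$. The Grothendieck trace $Rh_*\Omega^d_{X'}\to\Omega^d_X$ therefore gives a map $Rh_*\mathcal O(-D')\to\mathcal O(-D)$. Its composite with pullback is multiplication by the degree. Since $F'=F\times_XX'$, it suffices to prove the vanishing after pullback along $h$.

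Take $h=[t^{-r}]$ and translate on the right by $t^r$. We may then assume:

* $X$ is deep, of level contained in $\mathbf G[m]$;
* $m\ge r$ is so large that $\kappa\equiv1\bmod p$ on $\mathbf H[m]$;
* the domain is $Y=F(\Theta_0)$, and $\mathcal L$ is defined by the torsor $t^r\widetilde\Theta_rt^{-r}$.

**Step 2: pushing forward to $X$.** Put $\mathbf I=\bar{\mathbf N}\mathbf L^{\rm der}$ and $\mathbf I_M=\mathbf I\cap\mathbf M$. Let
$$\boldsymbol\Theta\subset\mathbf G/\mathbf B,\qquad \mathbf V\subset\mathbf{Fl},\qquad\widetilde{\mathbf V}\subset\mathbf G/\mathbf R$$
be the $\mathbf I$-orbits of the base points. The first two are open, and $\boldsymbol\Theta[0]=\Theta_0$.

We have $\mathbf I\cap\mathbf P=\mathbf I_M\ltimes(\mathbf I\cap\mathbf R)$. So $\widetilde{\mathbf V}\to\mathbf V$ is an $\mathbf I_M$-torsor, trivial on translates of the big cell. The map $\boldsymbol\Theta\to\mathbf V$ is the associated bundle with fibre
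$$\boldsymbol\Phi=\mathbf I_M/(\mathbf I_M\cap\mathbf B)\cong(\bar{\mathbf N}\cap\mathbf M)\times(\text{flag variety of }\mathbf L\cap\mathbf M).$$

The weight $\sigma$ is $L$-dominant by $(*)$, because $\delta$ is dominant. By Kempf vanishing, $\mathcal O(\sigma)$ has no higher cohomology on $\boldsymbol\Phi$, and $E_\sigma=H^0(\boldsymbol\Phi,\mathcal O(\sigma))$ is free over $\mathcal O_C$. Let $\mathcal F_\sigma$ be the associated locally free sheaf on $\mathbf V_\Lambda$. Then
$$H^q(\mathbf V_\Lambda,\mathcal F_\sigma(k))=H^q(\boldsymbol\Theta_\Lambda,\mathcal O(\sigma+k\delta)).$$
Now $\boldsymbol\Theta\cong\bar{\mathbf N}\times\mathbf L/(\mathbf B\cap\mathbf L)$, and the line bundle comes from the second factor. So $(*)$ and Kempf vanishing show that $\mathcal F_\sigma$ is $c$-positive.

Let $V=\phi^{-1}\mathbf V_\Lambda\subset X$. Consider the integral points of $\mathbf G/\mathbf R$ lying in $\widetilde{\mathbf V}$ modulo $p^m$. They form a $\mathbf G[m]$-stable torsor over $\mathbf V[0]$ under $J=\mathbf I_M[0]\mathbf M[m]$. By §3.1 it gives an étale $J$-torsor on $V$, whose reduction modulo $p$ is $\phi^*\widetilde{\mathbf V}$.

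Let $W\to V$ be an affinoid étale chart trivialising this torsor. Then $Y_W=W\times\boldsymbol\Phi[0]$. A section of $\mathcal L$ over $Y_W\times\Delta$ is a function $\psi$ on $W\times\Delta\times J$ satisfying
$$\psi(gb)=\sigma(b)\kappa(a(b))\psi(g)\qquad(b\in J\cap B).$$

Since $a(J)\subset\mathbf H[m]$, we can divide $\psi$ by $\kappa\circ a$. This identifies $\mathcal L$ with the pullback of $\mathcal O(\sigma)$. Its cohomology on $Y_W\times\Delta$ is therefore $\mathcal O(W)\widehat\otimes A\widehat\otimes E_\sigma$, in degree zero.

The transition maps are those of $\mathcal O(\sigma)$ multiplied by values of $\kappa$ on $\mathbf H[m]$, which are $1$ modulo $p$. So the lattices $\mathcal O^+(W)\widehat\otimes A^\circ\widehat\otimes E_\sigma$ glue to a sheaf $\mathcal B^+$ on $V_{\text{ét}}$. It is locally a completed direct sum of copies of $\mathcal O^+$, and
$$\mathcal B^+/p\cong\phi^*(\mathcal F_\sigma\otimes_\Lambda A^\circ/p).\tag{3}$$
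Here $A^\circ/p$ is free over $\Lambda$. Put $\mathcal B=\mathcal B^+[1/p]$. For any vector bundle $\mathcal V$ on $X$, the Leray spectral sequence gives
$$H^q(Y\times\Delta,\mathcal L\otimes\mathcal V(-D))=H^q(V_{\text{ét}},\mathcal B\otimes\mathcal V(-D)).\tag{4}$$
These groups vanish for $q>n$, because $\dim(Y\times\Delta)\le n$.

**Step 3: a Hodge–Tate spectral sequence.** Write $\Omega^{-i}$ for the dual of $\Omega^i_X(\log D)$. By (A), its lattice reduces to $\phi^*\Omega^i_{\mathbf{Fl}}$. Let $\mathcal C$ be the tensor product of $\mathcal B$ with at most $n$ bundles of the form $\Omega^{-i}$, with its lattice $\mathcal C^+$. On $V_{\text{ét}}$ put
$$\mathcal K^+=R\varprojlim_s\,j_!j^*(\mathcal C^+/p^s),\qquad\mathcal K=\mathcal K^+[1/p].$$

We first show that
$$H^q(V,\mathcal K)=0\qquad(q>d).\tag{5}$$
The complex $R\Gamma(V,\mathcal K^+)$ is derived $p$-complete. By (3) and Lemma 4.3, its reduction modulo $p$ has almost zero cohomology above degree $d$. So for $q>d$, the module $E=H^q(V,\mathcal K^+)$ satisfies $p^{1/2}E\subset pE$. Then $p^{1/2}E$ is both derived complete and $p$-divisible, hence zero. This proves (5).

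Next we show that
$$\mathcal H^i(\mathcal K)\cong\mathcal C\otimes\Omega_X^i(\log D)(-D).\tag{6}$$
First omit $j_!j^*$. Cup product and (C) give a canonical map
$$\mathcal C\otimes\Omega_X^i\to\mathcal H^i(R\varprojlim\mathcal C^+/p^s)[1/p].$$
On a chart $W$ as in (C) that trivialises $\mathcal C^+$, the complex $R\varprojlim R\Gamma(W,\mathcal C^+/p^s)$ is almost the derived completion of a direct sum of copies of $R\Gamma(W,\widehat{\mathcal O}^+)$. The errors in (C) are killed by a fixed power of $p$, so they remain bounded torsion after taking completed sums. Hence the map is an isomorphism.

The same holds on each closed stratum of $D$. The sheaf $\mathcal O^+/p^s$ of $X$ restricts to that of the stratum, as one sees on stalks. Now resolve $j_!j^*$ by restrictions to the strata, and use the exact sequence
$$0\to\Omega_X^i(\log D)(-D)\to\Omega_X^i\to\bigoplus_\alpha\Omega^i_{D_\alpha}\to\bigoplus_{\alpha<\beta}\Omega^i_{D_\alpha\cap D_\beta}\to\cdots .$$
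On affinoids this sequence stays exact after completed direct sums, by the open mapping theorem. This proves (6).

We obtain a spectral sequence
$$E_2^{q,i}=H^q\big(V,\mathcal C\otimes\Omega^i_X(\log D)(-D)\big)\Longrightarrow H^{q+i}(V,\mathcal K).\tag{7}$$

**Step 4: descending induction.** We prove the following for $q\ge1$:

> $H^q(V,\mathcal B\otimes\mathcal V(-D))=0$ whenever $\mathcal V$ is a tensor product of fewer than $q$ bundles $\Omega^{-i}$.

For $q>n$ this follows from (4). Let $1\le q\le n$, and assume the statement in all larger degrees. Apply (7) to $\mathcal C=\mathcal B\otimes\mathcal V\otimes\Omega^{-d}$. Then
$$E_2^{q',i}=H^{q'}\big(V,\mathcal B\otimes\mathcal V\otimes\Omega^{-(d-i)}(-D)\big)\qquad(0\le i\le d).$$
This vanishes for $q'>q$ by induction, and there are no rows with $i>d$. So no differential enters or leaves $E_2^{q,d}$. It is therefore a subquotient of $H^{q+d}(V,\mathcal K)$, which is zero by (5). Since $E_2^{q,d}=H^q(V,\mathcal B\otimes\mathcal V(-D))$, the induction is complete.

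Taking $\mathcal V=\mathcal O$ in (4) proves the theorem. ∎

## 6. Classicality

**Theorem 6.1.** *Let $\nu=\sigma+\chi$ and $k\ge1$. If $\nu'=\nu-k\lambda$ is dominant, then every element of a generalised $U$-eigenspace of slope $<k$ in $S^\dagger_\sigma(\chi\epsilon)$ is classical.*

*Proof.* By §3.4 we may shrink $L_0$ and work with sections of $\mathcal L_\nu$ at a level $K_r$ with $r\ge4$.

**Norms.** For a dominant weight $\xi$, let $V_\xi$ be the irreducible representation of $G_C$ with highest weight vector $v_\xi$. Write $V_\xi=\bigoplus_{i\ge0}V_{\xi,i}$, where $\xi(t)t^{-1}$ acts on $V_{\xi,i}$ by $p^i$. Let $\|\cdot\|_0$ be the norm of a $\mathbf G$-stable lattice, and put
$$\|v\|=\max_ip^{2i}\|v_i\|_0 .$$
The group $L_0$ preserves the grading and the norm. Elements of $N_0$ and $\bar N_r$ satisfy $\|g-1\|\le p^{-2}$. So $K_r$ acts isometrically. Also $\xi(t)t^{-1}$ has norm at most $1$.

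The space $V_{\lambda,0}$ is a line. For $gB\in G/B$ put $v=gv_\lambda$. Define quasi-compact opens
$$\Xi=\{\|v_0\|\ge p^{-1}\|v\|\},\qquad\Xi'=\{\|v_0\|\le p^{-1}\|v\|\}.$$
They cover $G/B$, and they are $K_r$-stable by the estimates above. We have $\Theta_r\subset\Xi$ and $t^{-1}\Xi\subset\Xi$. Moreover $\Xi\subset\{v_0\ne0\}=\bar NQ/B$, so $t^{-s}\Xi\subset\Theta_r$ for large $s$.

Give $\mathcal L_\nu$ the continuous metric
$$|f|(y)=\frac{|f(y)|}{\|\Pi(y)v_{\nu'}\|\;\|\Pi(y)v_\lambda\|^k}.$$
For $u\in N_0$ and $y'=t^{-1}u^{-1}yt$, we have $\Pi(y')v_\xi=\xi(t)t^{-1}u^{-1}\Pi(y)v_\xi$. So passing from $y$ to $y'$ increases neither norm in the denominator. If $y$ lies over $\Xi'$, the second norm is multiplied by at most $p^{-1}$. Therefore
$$|Uf|(y)\le p^{-k}\max_{y'}|f|(y')\qquad\text{over }\Xi'.\tag{8}$$
This estimate holds for each term of $U$ separately.

**Extension to $F(\Xi)$.** Let $\mathbf f$ be a basis, written as a column, of a finite-dimensional $U$-stable space of slopes $<k$. After triangularising $U$ and rescaling the basis, we have
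$$\mathbf f=\Gamma\,U\mathbf f,$$
where $\Gamma$ is a constant matrix with entries of absolute value at most $\theta p^k$, for some $\theta<1$. For large $s$, the formula $\Gamma^sU^s\mathbf f$ extends $\mathbf f$ to cuspidal sections on $F(\Xi)$ satisfying the same equation. Let $\beta>0$ bound their norms.

**Gluing.** Let $F^\circ=F\setminus D$. There $U$ is given by a finite étale correspondence. Let $\mathcal Q_s$ be the étale sheaf on $F^\circ$ obtained as the quotient of $\mathcal L_\nu$ by the sections of norm at most $\beta\theta^s$.

We construct columns $\mathbf g_s$ of global sections of $\mathcal Q_s$ that agree with $\mathbf f$ over $\Xi$. Put $\mathbf g_0=0$ and
$$\mathbf g_{s+1}=\begin{cases}\mathbf f&\text{over }\Xi,\\ \Gamma\,U\mathbf g_s&\text{over }\Xi'.\end{cases}$$
The second expression is well defined in $\mathcal Q_{s+1}$ by (8). The two expressions agree on the overlap, because the correspondence preserves $\Xi$ and $\mathbf f=\Gamma U\mathbf f$ there. By induction, $\mathbf g_{s+1}$ reduces to $\mathbf g_s$.

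The compatible system $(\mathbf g_s)$ gives sections of $\mathcal L_\nu\otimes\widehat{\mathcal O}$. By (C) in degree zero, these form a column $\mathbf g$ of analytic sections on $F^\circ$, of norm at most $\beta$. By the Riemann extension theorem for bounded functions [Ba], $\mathbf g$ extends to $F$. It agrees with $\mathbf f$ over $\Xi$, and it satisfies $\mathbf g=\Gamma U\mathbf g$ everywhere.

**Cuspidality.** Let $\beta'=\sup_D|\mathbf g|$. The sections vanish on the part of $D$ over $\Xi$. Hecke maps preserve the boundary, so (8) gives $\beta'\le\theta\beta'$. Hence $\beta'=0$. ∎

## 7. Proof of the Main Theorem

Part (3) is Lemma 3.1 and Theorem 6.1.

**Projectivity and base change.** Exhaust $\mathcal W$ by finite disjoint unions of closed polydiscs $\Delta=\operatorname{Sp}A$. Take a finite affinoid cover $(W_\alpha)$ of $F(\Theta_r)$. Let $\check C^\bullet$ be the alternating Čech complex of $\mathcal L(-D)$ for the cover $(W_\alpha\times\Delta)$.

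Its terms are sums of finite projective modules over rings $\mathcal O(W)\widehat\otimes A$, so they are projective Banach $A$-modules. The complex is bounded, and it is exact in positive degrees by Theorem 5.1. It therefore splits continuously, starting from the top degree. Thus $S_r(\Delta)$ is a direct summand of $\check C^0$, and its formation commutes with base change. In particular,
$$S_r(\Delta)\widehat\otimes_A\kappa=S_r(\{\kappa\})\qquad\text{for every }\kappa\in\Delta(C).\tag{9}$$

**Compactness.** In the Berkovich topology, $\Theta_{r+1}$ lies in the interior of $\Theta_r$. The same holds for the corresponding subsets of the proper space $F$ at level $K_{r+1}$. So we can cover $F(\Theta_{r+1})$ by finitely many affinoids, each relatively compact in an affinoid of $F(\Theta_r)$.

Restriction from $S_r(\Delta)$ to the resulting $\check C^0$ is compact. Composing with the projection onto $S_{r+1}(\Delta)$ shows that $S_r(\Delta)\to S_{r+1}(\Delta)$ is compact. By (1), $U$ is compact for large $r$, and consecutive modules $S_r(\Delta)$ are linked.

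**Parts (1) and (2).** Apply (F). The resulting eigenvarieties are independent of $r$, and they glue as $\Delta$ grows. The Riesz summands give the coherent sheaf, which is locally finite projective over $\mathcal W$. This proves part (1). By the links, $S_r(\{\kappa\})$ and $S^\dagger_\sigma(\kappa)$ have the same finite slope part. So (9) and (F) give part (2).

**Part (4).** Let $x\in\mathcal E$ have weight $\chi_0\epsilon$. It has arbitrarily small affinoid neighbourhoods $\mathcal E'$ that are finite and torsion-free over a small polydisc $\Delta'$. Every irreducible component of $\mathcal E'$ surjects onto $\Delta'$. Choose $k\ge1$ larger than all slopes on $\mathcal E'$.

Call $\chi\epsilon\in\Delta'$ *good* if $\sigma+\chi-k\lambda$ is dominant. By parts (2) and (3), every point of $\mathcal E'$ over a good weight is classical.

For sufficiently divisible $e$, the weights $\chi\epsilon$ with $\chi\in\chi_0+eX^*(H_C)$ lie in $\Delta'$. In logarithmic coordinates they form a translate of the $\mathbb Z$-span of a basis, so they are Zariski dense. Each of them is the $p$-adic limit of the weights $(\chi+s!\,\lambda)\epsilon$. These are good for large $s$, because $\sigma$ is $L$-dominant and $\lambda$ is positive on the simple coroots outside $L$.

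Thus good weights are Zariski dense in $\Delta'$, and classical points are Zariski dense in $\mathcal E'$. This is the accumulation statement.

Finally, by (F), the image of any irreducible component of $\mathcal E$ contains a non-empty Zariski open subset of a polydisc in the exhaustion. We may take these polydiscs to be centred at finite order characters, so that locally algebraic weights are Zariski dense in them. Every component therefore contains a point of locally algebraic weight. Accumulation at that point shows that classical points are Zariski dense in the component. ∎
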